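# Continuous quantum error correction by cooling has a threshold in one dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that cooling can protect quantum information in a chain of qubits whose Hamiltonian is static and contains only short-range two-qubit terms. There is no clock and no noiseless controller, and no coupling or rate grows with the chain. The noise may be any weak local perturbation, including coherent and non-Markovian ones. Below a constant threshold, $n$ qubits store $n/\mathrm{polylog}\,n$ logical qubits for a time $\exp(n/\mathrm{polylog}\,n)$. Both the number of logical qubits and the logarithm of the lifetime are optimal up to polylogarithmic factors. The couplings vary along the chain, and the constants are far from practical.

## I. Introduction

Error correction removes the entropy that noise puts into a system, so it can be regarded as refrigeration. Sarovar and Milburn [1] built a scheme on this idea. They coupled the three-qubit code to two continuously cooled ancillas through a static Hamiltonian, and found numerically that bit flips are suppressed. Their Hamiltonian has five-body terms, their ancillas are free of errors, and the protection improves only as the coupling and cooling grow stronger. They left open whether simpler couplings can correct errors.

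Later work falls into three groups. The first extends continuous correction to general codes [2–4], using many-body recovery operations whose rates must grow to give a growing lifetime. Pastawski, Clemente and Cirac [5] asked for a memory based on local dissipation of fixed strength, and gave numerical evidence for one in four dimensions.

The second group couples a many-body Hamiltonian to a thermal bath. Such memories exist in four dimensions [6], where they survive weak perturbations in equilibrium [7], and in three [8]. Yuan [9] nearly attains the limit $\log T=O(L^{D-2})$ for his class of thermal models of side $L$ in dimension $D\ge3$.

The third group uses a global clock. Clocked circuits have a threshold even on a line [10–12], and in two dimensions the control can be made very simple [13]. Dünnweber, Styliaris and Trivedi [14] constructed a translation-invariant automaton in two dimensions, and outlined a continuous time version whose proof they left open. Douglas and Mghirbi [15] obtained a translation-invariant, time-periodic memory on a ring, with a lifetime bound linear in its length. Drechsler, Oreg and Aharonov [16] proved a threshold for a periodically driven Lindbladian in four dimensions. The time-independent results that they survey outside equilibrium assume noiseless classical processing, heralded noise, or size-dependent parameters.

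We show that the resources of Ref. [1] suffice in one dimension, with two-qubit couplings. To our knowledge this is the first threshold theorem for a time-independent local Lindbladian in fewer than three dimensions with every degree of freedom noisy. We also know of no geometrically local time-independent memory, in any dimension, with a proven log-lifetime nearly linear in the number of qubits. Unlike Refs. [14–16], we do not impose translation invariance.

The main obstacle is timing. On a line, a fault can shift the local clocks on one side relative to those on the other, and a local rule cannot tell which side is right. We therefore never synchronize more than a bounded stretch at any one scale. We use a hierarchy of simulations in the manner of Gács [17]; a classical hierarchy built into the rules goes back to Tsirelson [18]. Each level has a step that suppresses faults and a step that restores a fixed cell size, a pattern borrowed from Dinur [19]. A good LDPC code sits above a hierarchy of polylogarithmic size, as in Ref. [20].

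Section II states the result and introduces the codes. Section III builds a memory from local operations that occur at uncontrolled times. Section IV realizes these operations by cooling and completes the proof, and Section V discusses the result. The appendices contain an estimate on fault paths and an upper bound on the lifetime.

## II. Error correction without a clock

### A. The error model

Consider $n$ qubits on a line, some of which are ancillas cooled at rate $\lambda$. The chain and a bath obey

$$
\frac{d\rho}{dt}=-i[H,\rho]+\lambda\sum_a\mathcal D[\sigma_a^-]\rho+\mathcal L_{\rm bath}\rho+\sum_{j=1}^n\mathcal N_j(t)\rho, \tag{1}
$$

where $\mathcal D[A]\rho=A\rho A^\dagger-\frac12\{A^\dagger A,\rho\}$ and $\sigma^-=|0\rangle\langle1|$.

The bath has any finite dimension, any Lindblad generator, and any initial state uncorrelated with the input. Each $\mathcal N_j(t)$ is a Lindblad generator, possibly with a Hamiltonian part, acting on qubits $j,\dots,j+r-1$ and on the bath. Its diamond norm is at most $\gamma$. This covers decoherence of every qubit, miscalibration, heating of the ancillas, and bounded coupling to a shared bath with memory. Let $\Lambda_T$ be the resulting channel on the chain after time $T$.

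**Theorem.** *For every $r$ there are constants $C,\gamma_0>0$ and an infinite family of chains with the following properties.*

1. *$H$ is time independent. Each term acts on at most two qubits, at distance at most $C$, and the terms on any one qubit have total norm at most $C\lambda$.*
2. *A chain of the family stores $k$ qubits and has length $n\le Ck(\log k)^C$.*
3. *There are an encoding isometry and a decoding channel, independent of the noise and of $T$, such that for all $\gamma\le\gamma_0\lambda$ and $T\ge0$,*

$$
\|\mathrm{Dec}\circ\Lambda_T\circ\mathrm{Enc}-\mathrm{id}\|_\diamond\le(1+\lambda T)\,2^{-k}. \tag{2}
$$

As usual for memories, encoding and final decoding are ideal. Appendix B shows that no chain of bounded strength can survive depolarizing noise for longer than $\exp[O(n\log n)]$.

### B. Machines and runs

A *machine* is a row of cells, each holding finitely many *sites* (bits or qubits), with one operation $O_j$ for each cell $j$. We use two kinds.

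In a *bond machine* of size $s$, a cell has at most $s$ sites, and $O_j$ is a list of at most $s$ *instructions* on cells $j$ and $j+1$. An instruction assigns a function of bits to a bit, applies $X$, $Z$ or CNOT, or measures $X$ or $Z$ into a bit. It may be conditioned on a function of the bits. It never reads the bit that it writes.

In a *flip machine* of weight $\omega$, $O_i$ acts on cells $i-1,i,i+1$. Depending on the bits, it measures a product of at most $\omega$ operators $X$, or of at most $\omega$ operators $Z$, or nothing. It then flips at most one bit, chosen according to the bits and the outcome. No site that $O_i$ may flip or measure is used by $O_{i'}$ when $|i-i'|\ge2$.

These measurements are internal and require no observer. In Section IV they result from cooling.

A *run* starts from fixed bit values and is a finite sequence of events at times in $[0,T]$. The events are:

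- a *firing* of an operation, with specified outcomes;
- a *fault*, which sets one bit arbitrarily or applies any linear operator to one qubit, and may be trivial;
- in a flip machine, a *peek*, which is a firing with the flip omitted.

Time is divided into equal *windows*, and a *box* is one cell during one window. The only condition on timing is that every box whose window is complete contains a firing of its operation or a fault. There is no upper limit on speed.

The *operator* of a run is the product of the operators of its events. We ignore runs whose operator is zero.

One machine *simulates* another if there are an encoding and a decoding with the following property. For every run of the first and every Kraus operator of the decoder, the product (decoder)(run)(encoder) is a linear combination of operators of runs of the second. These runs must end with the bit values that the decoder outputs. Simulations compose. Linearity also lets us expand faults in Pauli operators whenever convenient.

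Both machines are laid out on the same segment. For a box $B$ of the simulated machine, $F'(B)$ denotes its number of faults. The region within ten such boxes of $B$, in space and time, is $B^+$. The number of faults of the simulating machine in boxes meeting $B^+$ is $F(B^+)$.

### C. Error correction using codes

Fix an integer $e$ and put $m=14e+1$. Encode a bit in $m$ bits, and a qubit in an $m\times m$ array, which is the Bacon–Shor code [21]. Let $X_a$ be the product of $X$ over row $a$, and $Z_b$ the product of $Z$ over column $b$.

A bit register has one *list*, its bits. A qubit register has two, $(X_a)$ and $(Z_b)$. The *defect* of a list is the number of entries that differ from its majority. The products $X_aX_{a'}$ and $Z_bZ_{b'}$ commute with every entry, so we may take them, and hence the defects, to be sharp. The two majorities anticommute and define the logical qubit as a tensor factor. An operator that preserves both acts trivially on this factor.

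**Property 1.** *For each operation of a bond machine there is a program on the registers of its two cells and some scratch bits, made of instructions and of $XX$ and $ZZ$ measurements, with the following behaviour when at most $e$ single-site errors are inserted. All output defects are at most $2e$. The logical action is a firing of the operation, preceded by an arbitrary operator on any cell that had an input defect above $3e$.*

*Proof.* A *vote* on column $b$ measures $Z\otimes Z$ between column $b$ and each other column, in every row, and records the outcomes. If the record puts $Z_b$ in the minority, it applies $X$ to one qubit of column $b$. These operations commute with every entry other than $Z_b$. Votes on rows are the same with $X$ and $Z$ exchanged. A vote on a bit computes the majority and copies it to that bit.

An error-free vote moves its entry to the majority. An error changes at most one entry of each list directly, and falsifies at most one vote.

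A *refresh* consists of $e+1$ rounds, each of which votes on every entry. One round is free of errors and leaves every list unanimous. So after a refresh all defects are at most $2e$, whatever the input. A list that starts with defect at most $5e$ keeps its majority, because $7e<m/2$.

The program is a refresh, followed by a gadget and another refresh for each instruction. All conditions and functions are evaluated on majorities. An assignment is made $m$ times. Logical $X$ is $X$ on one row, and logical $Z$ is $Z$ on one column. CNOT is transversal, and so multiplies lists entry by entry. Each gadget leaves defects of at most $2e+2e+e=5e$ and acts correctly on the majorities.

To measure $Z$, measure all $m^2$ qubits and assign the majority of the recorded column parities to each of the $m$ target bits. At most $3e$ parities disagree with the logical value $z$. So the target register receives $z$, and the column list keeps majority $z$ through the next refresh. The logical action is therefore $|z\rangle\langle z|$. Measurement of $X$ is symmetric. ∎

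## III. The continuous time implementation

### A. Counters

Programs will be sequenced by a Johnson counter. It has $N$ bits, and its valid values are the $2N$ words $1^p0^{N-p}$ and $0^p1^{N-p}$, $0\le p<N$, in cyclic order. Hamming distance between valid values equals distance around the cycle.

A *process* is an operation of a flip machine that owns a counter and has one *step* for each valid value. If the counter is invalid, a firing flips one bit towards the nearest valid value. Otherwise it works on the current step, unless a rule given below makes it wait.

A step has a target bit, and obtains a value from other bits or from a measurement. If the target differs from that value, the firing flips it. If they agree, or if the step is idle, the firing advances the counter. Repeating a measurement repeats its outcome, so an undisturbed step takes at most two firings, and peeks have no effect on it.

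The *reading* is the last valid value of the counter. When it changes other than by an advance, we treat the change as a sequence of unit *slips* along the shorter arc. Faults and slips are *disturbances*.

Unroll the cycle and group consecutive steps into *segments*. A segment is *spoilt* if a fault occurs while the reading is in it, or if a slip begins or ends in it.

**Property 2.** *(i) Slips can be charged to faults in the counter's cell during the preceding $3N+2$ windows, at most two to each fault. (ii) A disturbance spoils at most two segments. An unspoilt segment is executed once, after all work on earlier segments and before all work on later ones.*

*Proof.* Consider a period of invalidity containing $f$ faults. Each firing lowers the distance to the valid set, so there are at most $f$ firings, and the reading jumps by at most $\min(2f,N)$.

This proves (i) unless the period contains $3N$ complete windows. In that case suppose that the last $3N$ of them hold $f'$ faults. They hold at most $N+f'$ firings, and each holds a firing or a fault. Hence $f'\ge N$, and we charge those faults.

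For (ii), an unspoilt segment is entered and left by advances. Returning to it, or to an earlier segment, would require a slip into it. ∎

### B. Suppressing faults

**Property 3.** *For every integer $t\ge3$, a bond machine of size $s$ with an even number of cells is simulated by a flip machine of weight 2 with half as many cells. With $F=F(B^+)$,*

$$
F'(B)=0\ \text{ if }F\le t/3,\qquad F'(B)\le16s\,(1+F/t)\ \text{ always}. \tag{3}
$$

*The cell size of the flip machine and the ratio of window lengths depend only on $s$ and $t$.*

*Proof.* **Construction.** Cell $i$ of the flip machine holds the registers of cells $2i-1$ and $2i$, encoded with $e=7t$, and the counter and scratch sites of process $i$. This process alternates between two *tasks* of $N$ steps each, which are the programs of Property 1 for $O_{2i-1}$ and $O_{2i}$. So processes $i$ and $i+1$ share the registers of cell $2i+1$. We call them *rivals* for that cell.

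Each instruction becomes one segment. To do this, give each qubit two bits that record a Pauli frame, and describe all states with the frame applied. Pauli gates update the frame, and measurement outcomes are corrected by it. A CNOT from $c$ to $d$ uses a scratch qubit $a$ and the measurements $X_a$, $Z_cZ_a$, $X_aX_d$, $Z_a$, following the parity-measurement construction of Ref. [22]. For outcomes $m_0,\dots,m_3\in\{0,1\}$ this gives CNOT followed by $Z_c^{m_0+m_2}X_d^{m_1+m_3}$. Scratch sites are initialized within each segment.

A process at position $p\in\{0,\dots,N-1\}$ of a task has *depth* $\min(p+1,N-p)$ in that task and depth 0 in its other task. Positions of depth at most $2t+2$ are idle. The program occupies the positions between, which we call *active*.

A process waits while a neighbour's counter is invalid. Suppose that both rivals are in the tasks using their shared cell, the left one at $p$ and the right one at $p'$. Then exactly one of them waits. It is the left one if $p<p'$ or $(p,p')=(1,0)$, and the right one otherwise.

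The decoder first continues the run without faults, at time $T$. It repairs all counters and completes every task whose position is at least 2. This is possible because, of two rivals at such positions, one is free to move. It then outputs the logical sites.

**Progress.** Suppose that no faults occur within two cells of a process. The nearby counters become valid within $N$ windows. If the process waits, its rival does not. Within $O(N)$ windows the rival either has to wait itself or finishes its task.

A rival that re-enters the task is stopped at position 0 or 1 until the process moves. This is the purpose of the exception at $(1,0)$. So the reading advances at least once every $O(N)$ windows.

We can therefore choose the window ratio so that, when $F\le t/3$, each complete simulated window near $B$ contains a complete execution of each nearby task. We also take it larger than $3N+2$. By Property 2 there are then at most $3F$ disturbances near $B$, for any $F$.

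**Exclusion.** Let $v$ be the smaller of two rivals' depths in the tasks using their shared cell. A slip changes $v$ by at most 1. An advance never raises $\max(v,2)$: apart from the exception, only a process that is not behind can move, and its depth rises only when it is already at least the other's.

A *visit* is a maximal interval during which a reading stays in one task. A visit of process $i$ is *bad* if it contains more than $t$ disturbances in cells $i-1,i,i+1$. It is *good* if it is not bad and reaches an active position.

A good visit begins at position 0 and ends by leaving from position $N-1$, since anything else needs more than $t$ slips. Its *core* runs from its first arrival at an active position to its last departure from one.

At the start of a visit $v\le1$, so $v\le t+2$ throughout a good visit. During the core the process has depth at least $t+3$. Its rival thus has depth at most $t+2$, and does not touch the shared registers.

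At most $2t$ instructions of the core are spoilt, and each involves at most three sites other than scratch. By Property 2 and linearity, the core acts as the program with at most $3\cdot2t+t=e$ errors inserted. Property 1 applies.

**The simulated run.** For a simulated cell $j$, call the intervals between good cores on that cell *gaps*, including the first and last. A gap is *dirty* if some process works at an active position on the cell during it, or if the cell suffers more than $t$ faults in it. After any other gap, the majorities are unchanged and the defects are at most $2e+t\le3e$.

Record one firing at the start of each good core. At the end of each dirty gap record $s$ faults, one per site; by linearity these account for an arbitrary operator on the cell. Add a trivial fault to any complete box without a firing. This is the required run.

If $F\le t/3$, all visits near $B$ are short and none is bad. The gaps are then short and not dirty, and $B$ contains a firing if its window is complete. This gives the first bound.

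In general let $D\le3F$ count the nearby disturbances in the window of $B$. All but one of the gaps ending in this window lie inside it. At most $D/t$ of these hold more than $t$ faults. Any other dirty gap contains activity from a bad visit.

Each of the at most two processes concerned has at most $2+D/t$ bad visits meeting the window. A visit that is active in two different gaps falls to depth at most $t+2$ during the intervening core. It therefore slips more than $t$ times between them.

The number of dirty gaps ending in the window is thus at most $1+D/t+2(2+2D/t)=5+5D/t$. The second bound follows. ∎

### C. Restoring the cell size

Property 3 enlarges the cells. The next simulation shrinks them to a fixed size, and multiplies the number of faults only by a fixed constant. Recovery from arbitrary control states is self-stabilization in Dijkstra's sense [23], and the ordering of the forks below is Lynch's [24].

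**Property 4.** *Consider a flip machine of weight $\omega$ with at most $Q$ sites per cell. Suppose that a fixed universal Turing machine, given a read-only program, computes the choices of each $O_i$ from the bits in space $Q$ and time $R\le2^Q$. Then the flip machine is simulated by a bond machine of size $s_0$ with $Q$ times as many cells. The window ratio is $\mathrm{poly}(Q,R)$, and*

$$
F'(B)\le c\,F(B^+), \tag{4}
$$

*with an extra $c$ for boxes in the last two windows. The constants $s_0$ and $c$ depend only on $\omega$.*

*Proof.* **Construction.** Spread the sites of cell $i$ over a block of $Q$ cells, and call them *memory*. Controller $i$ spans blocks $i-1,i,i+1$, on a track labelled by $i\bmod3$. Its program and all markers are built into the operations, not stored in sites.

A track cell has a tape symbol, a timer bit, a probe qubit, and a status $P$, $R_u$ or $L_u$. Here $u$ is one of finitely many head states. The head moves, carrying its probe, by the rules

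$$
(R_u,\text{any})\to(P,R_{u'}),\qquad(P,L_u)\to(L_{u'},L_\emptyset),
$$

where $\emptyset$ is an inert state. At the left end $L$ turns into $R$. At the right end $R$ turns into $L$, and $P$ is read as $L_\emptyset$.

The leftmost status other than $P$ is the *true head*. It can always move, and it overwrites whatever lies ahead of it. A *trip* is the interval between two turns at the left end. A trip with no fault in the span lasts $O(Q)$ windows and eliminates all other heads. A trip is *clean* if neither it nor the preceding trip has a fault in the span.

Adjacent controllers $i$ and $i+1$ share a bit, their *fork*, which names one of them as its owner. A head can give a fork away but can never take it. The fork is *primary* if $i$ is odd and *secondary* otherwise. Forks missing at the ends count as owned.

A controller follows this schedule.

1. A test trip reads both forks. If the primary is not owned, the next trip gives away the secondary. The test repeats until both are found owned.
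2. One trip resets the tape and a binary timer of $\lceil\log_2R\rceil$ bits.
3. Each following trip performs one step of the Turing machine and increments the timer, until it overflows. The computation marks the qubits to measure and the bit to flip for each outcome.
4. An *action trip* resets the probe and collects the marked parity by CNOTs on the way out. It measures the probe at the far end, and flips the marked bit on the way back.
5. One trip gives away both forks, and the controller returns to the test.

An *access* is a CNOT with, or a flip of, a memory site. It is possible only at sites that $O_i$ may measure or flip. The head state includes a *budget*, and each access uses up one unit. A turn at the left end sets the budget to $\omega+1$ for an action trip and to zero otherwise. This is what prevents a corrupted head from damaging a whole block.

All these rules involve a bounded number of sites and instructions. The decoder discards everything but the memory.

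**The simulated run.** A *transaction* is a sequence of clean trips from a successful test through a completed action trip. After the test its controller owns both forks, so these working periods do not overlap for adjacent controllers.

Call an access *stray* if it belongs to no transaction. Call a transaction *proper* if no stray access touches its span during its working period. In a proper transaction nothing else changes the sites used by $O_i$, so it is exactly a firing.

Record these firings. Record as faults all faults on memory and all accesses outside proper transactions. Add a trivial fault to any complete box without a firing.

**Progress.** Suppose that no faults occur within three blocks of block $i$. From any state, a controller returns to the test within $O(R)$ trips. The owner of a secondary fork gives it away after its next test, either at once or after a transaction.

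A controller that owns its primary keeps it until stage 5, and gives up the secondary at most once more before then. It thus soon holds both, completes a transaction, and passes the primary on.

Hence, after $\mathrm{poly}(Q,R)$ windows, stray accesses have ceased and controller $i$ has completed a proper transaction. Choose the window ratio so that fewer than $Q$ faults always leave such a stretch in each simulated window.

**Counting.** Put $F=F(B^+)$. If $F=0$, the only faults recorded in $B$ are the $O(1)$ caused by action trips unfinished at time $T$. So let $F\ge1$, and consider a controller within distance 3.

If $F\ge Q$, the total budget on its track at the start of the window is $O(Q)=O(F)$. If $F<Q$, start counting instead at the end of a fault-free trip in the previous window, or at time 0. The total budget is then at most $\omega+1$.

Afterwards, budget for stray accesses has two sources, each supplying at most $\omega+1$ at a time. These are faults, and action trips that do not end a transaction.

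Assign each such completed action trip to the last unclean trip at or before it. An unclean trip is assigned at most twice, and a fault makes at most two trips unclean. So there are $O(F)$ stray accesses.

A stray access makes at most three transactions improper. At most two transactions per controller cross the boundaries of the window. Each transaction has at most $\omega+1$ accesses, and Eq. (4) follows. ∎

### D. The outer code

We use one result from coding theory, due to Leverrier and Zémor (Theorems 1 and 2 of Ref. [25]). There are constants $\omega,\delta>0$ and an infinite family of CSS codes of length $b$ with the following properties:

- they have $\Omega(b)$ logical qubits and $O(b)$ checks of weight at most $\omega$;
- a linear-time syndrome decoder corrects, up to a stabilizer, every Pauli error of weight at most $\delta b$.

This fixes $\omega\ge2$, and hence $s_0$ and $c$, for the rest of the paper. Put $u=\lfloor\delta b\rfloor$, with $b$ large.

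**Property 5.** *There is a flip machine of weight $\omega$ with a single cell that meets the conditions of Property 4 with $Q=b\,\mathrm{polylog}\,b$ and $R=\mathrm{poly}(b)$, and has the following property. Divide time into epochs of a suitable number, $\mathrm{poly}(b)$, of windows. If every epoch has at most $u/12$ faults, then after decoding the run acts as a multiple of the identity on the logical qubits.*

*Proof.* An ideal controller measures one check per *cycle*, and all checks in each *round*. It keeps a Pauli frame $f$. Whenever the last $2u+1$ rounds have given the same syndrome, it adds the syndrome of $f$, decodes, and multiplies $f$ by the result. This is Shor's repetition rule [26]. The controller's state $y$ has $O(b)$ bits.

Store $y$ in two registers $Y$ and $Y'$, using a Reed–Solomon code of $O(b\log b)$ bits that corrects $3u$ errors. A third register $G$ has $2u+1$ bits. One process, whose steps are its segments, runs this cycle:

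1. For each bit of $G$, measure into it the check specified by the decoding of $Y$.
2. Perform $2u+1$ special steps. Each flips a minority bit of $G$ if there is one, and otherwise advances the counter.
3. Write to $Y'$, bit by bit, the encoding of the next state, computed from $Y$ and the majority of $G$.
4. Write to $Y$, bit by bit, the re-encoded decoding of $Y'$.

There are $O(b\log b)$ steps. Each is computable in space $b\,\mathrm{polylog}\,b$ and polynomial time, with the decoders cut off if they overrun.

Choose the epoch so that $u$ faults always leave a fault-free stretch containing $2u+3$ complete rounds. By Property 2, three consecutive epochs hold at most $u$ disturbances. The advance in one epoch far exceeds the slips, so any $2u+2$ consecutive rounds are executed within two consecutive epochs.

Each stage has at most $2u$ spoilt steps, and a spoilt step in stage 3 or 4 can affect only its own target. Inductively, each register is within distance $3u$ of the correct codeword whenever an unspoilt step reads it.

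Some step of stage 2 is unspoilt and leaves $G$ unanimous. At most $u$ faults follow in that cycle, so all of stage 3 sees the same majority. The process therefore follows the ideal controller, except that a cycle with a spoilt step may use a wrong outcome.

Only check measurements and faults touch the qubits. Their state is thus the encoded input times $E(\tau)$, the product of the Pauli faults up to time $\tau$.

Among any $2u+1$ consecutive rounds, one has no spoilt step. Every accepted syndrome is therefore the exact syndrome of some $E(\tau)$. An update occurs in each complete epoch, so successive reference times $\tau$ are separated by at most $u$ faults. By induction, $fE(\tau)$ is a stabilizer after every update.

The decoder continues without faults for $2u+3$ rounds, stops at the end of a cycle, applies $f$, and inverts the encoding. ∎

## IV. Physical implementation

### A. A two-body Hamiltonian

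Take a flip machine of weight 2 with cells of bounded size, and represent its bits by qubits in the computational basis.

For each operation $O_i$, each assignment $x$ of the bits in its three cells, and each outcome $\sigma=\pm1$, put a cooled ancilla $a$ in cell $i$. If nothing is measured, use only $\sigma=+1$. We write $a\in i$ and $n_a=|1\rangle\langle1|_a$. Two distinct ancillas *conflict*, written $a\sim a'$, if their cells are at distance at most 2.

The corresponding Kraus operator is $L_a=U_a\Pi_a$. Here $\Pi_a$ projects onto $x$ and the outcome, and $U_a$ is $X$ on the flipped bit, or the identity. Thus $\sum_{a\in i}L_a^\dagger L_a=1$.

Let $x'$ be the bit values after the flip, and define

$$
\Omega_a=3\sum_q\big(1-|x'_q\rangle\langle x'_q|_q\big)+\Omega_a'.
$$

The last term is $0$, $P_q-\sigma$, or $P_q-\sigma P_{q'}$, according as the measured observable is trivial, $P_q$, or $P_qP_{q'}$. Its eigenvalues lie in $\{0,\pm2\}$. So $\Omega_a$ is a sum of one-qubit terms whose kernel is exactly the range of $L_a$. The Hamiltonian is

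$$
H=\Delta H_0+\kappa\sum_aX_aU_a,\qquad H_0=\sum_an_a\Omega_a+\mu\sum_{a\sim a'}n_an_{a'}. \tag{5}
$$

Every term acts on at most two qubits. An ancilla is resonantly driven only when its move is allowed, and its decay makes the move irreversible. Cooled qubits were used to engineer jump operators in Refs. [5, 27]. Here the many-body conditions come from detunings.

**Property 6.** *For a large enough constant $\mu$, there is a local circuit $W$ of bounded depth with the following property. In the frame $W\rho W^\dagger$, Eq. (1) holds with $H$ replaced by $\Delta H_0+\kappa H_1$, where*

$$
H_1=\sum_aB_a\big(\sigma_a^+L_a+\mathrm{h.c.}\big),\qquad B_a=\prod_{a'\sim a}(1-n_{a'}).
$$

*The noise is replaced by terms $\mathcal V_i$, one per cell, of bounded range and of diamond norm at most $\epsilon=O(\gamma+\kappa(\kappa+\lambda)/\Delta)$.*

*Proof.* We use a local Schrieffer–Wolff rotation [28]. Group the terms of $H_0$ by the non-ancilla qubit on which they act. These groups commute with each other and with the remaining terms.

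Hence $X_aU_a=\sum_fA_f$, where $[H_0,A_f]=fA_f$ and each $A_f$ has bounded range. Only finitely many local patterns occur, so the nonzero $|f|$ are bounded below.

If $l\ge1$ conflicting ancillas are excited, raising $a$ changes the energy by $\mu l$ plus an amount bounded independently of $\mu$. For large $\mu$ this cannot vanish. If none is excited, the change is an eigenvalue of $\Omega_a$. Therefore $A_0=B_a(\sigma_a^+L_a+\mathrm{h.c.})$.

The operator $S_a=\sum_{f\ne0}A_f/f$ is anti-Hermitian, and $[S_a,H_0]=A_0-X_aU_a$. Let $W=\prod_ae^{\kappa S_a/\Delta}$, arranged in a bounded number of layers.

Conjugating a local term involves only boundedly many factors of $W$. Expanding them gives $\Delta H_0+\kappa H_1$, plus strictly local remainders of size $O(\kappa^2/\Delta)$. Each cooling term changes by $O(\lambda\kappa/\Delta)$, and each noise term keeps its norm. ∎

We work in this frame from now on, and include $W$ in the encoder and decoder.

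### B. From the master equation to runs

Expand the evolution in a Dyson series in the *jumps* $\lambda\sigma_a^-\rho\sigma_a^+$ and in the $\mathcal V_i$, which we call *insertions*. A *path* is one term, with specified times.

In this frame a physical decay equals a jump plus a small correction. We keep these corrections as separate insertions, included in the bound $\epsilon$. Give the flip machine windows of length $\tau$. A complete box *stalls* if it contains no jump of its ancillas and no such correction.

**Property 7.** *A path is a sum of maps $\rho\mapsto K\rho K'^\dagger$, tensored with maps on the bath. For each final value of the ancillas and bits, $K$ and $K'$ are linear combinations of operators of runs. Every fault in these runs is charged to an insertion or stall within a bounded number of boxes, and each of those is charged a bounded number of times.*

*Proof.* Expand the insertions in Pauli operators. Between events, expand $K$ in powers of $\Delta H_0+\kappa H_1$, keeping the diagonal damping. In each resulting term the ancillas and bits have definite values at all times.

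An *excursion* of $a\in i$ is a maximal interval with $n_a=1$. It is *hit* if an insertion touches cells $i-2,\dots,i+2$ during it or at its ends.

An excursion that is not hit begins with $B_a\sigma_a^+L_a$, and all conflicting ancillas stay at 0 throughout. The only term that can act on its three cells meanwhile is $n_a\Omega_a$, which annihilates the range of $L_a$.

If the excursion ends by a jump, or at time $T$, it contributes $L_a$, which we record as a firing at its end. If it ends through $H_1$, it contributes $L_a^\dagger L_a$, which is a peek.

Expand everything else in single-site operators. On a given site, multiply together those that lie between two consecutive firings or peeks whose three cells include that site. The product is one fault, and can be placed anywhere in that interval.

A hit excursion never overlaps an unhit excursion of a conflicting ancilla. So an interval containing any of these operators also contains a nearby insertion, and we place the fault at that time.

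It remains to add trivial faults to complete boxes without firings. Such a box has a stall, an insertion, or a jump that ends a hit excursion of some $a\in i$.

In the last case, let $A$ be the number of ancillas per cell. Suppose that this window and the previous $A+1$ had no stall at $i$ and no nearby insertion. Then $a$ was excited throughout those $A+1$ windows, so no ancilla of cell $i$ could be raised. Yet each of those windows contained a jump, which is impossible. ∎

Paths do not have probabilities, so we bound their norms, adapting the approach of Refs. [29, 30]. Let the variables $z_v$ be the number of insertions in each box and the stall indicator of each box. Write $\Lambda[\phi]$ for the sum of all paths weighted by $\phi(z)$.

**Property 8.** *For every $\eta>0$ one can choose $\kappa/\lambda$, $\lambda\tau\ge1$ and $\epsilon/\lambda>0$, independently of the chain length, so that for all integers $j_v\ge0$,*

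$$
\Big\|\Lambda\Big[\prod_v\binom{z_v}{j_v}\Big]\Big\|_\diamond\le\eta^{\sum_vj_v}. \tag{6}
$$

The proof is in Appendix A.

### C. Proof of the theorem

**The hierarchy.** Apply Property 4 to the machine of Property 5, and call the result $M_K$. Given $M_{h+1}$, obtain $M_h$ by applying Property 3 and then Property 4. Finally apply Property 3 to $M_0$ and realize the result by Eq. (5).

All the $M_h$ have size $s_0$. Once $t$ is fixed, only finitely many operations occur in the intermediate flip machines. A single even $Q\ge8$ therefore serves below the top, using lookup tables, and we take even block lengths at the top too. Each box of $M_{h+1}$ consists of a fixed number $V$ of boxes of $M_h$.

**Counting faults.** Let $F_h(B)$ count the faults of $M_h$. By Eqs. (3) and (4), when $t$ is large enough, $F_{h+1}(B)$ is at most a constant times the number of faults of $M_h$ within 40 level-$(h+1)$ boxes of $B$.

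The boxes grow geometrically. With Property 7, there are thus a fixed level $h_0$ and an integer $c_1$ such that $F_{h_0}(B)$ is at most $c_1$ times the number of insertions and stalls within 80 boxes of $B$.

Let $\nu_{h_0}(B)$ be $c_1$ times the number of insertions and stalls assigned to $B$ itself, and define

$$
\nu_{h+1}(B)=\Big\lfloor\tfrac12\sum_{B'\subset B}\nu_h(B')\Big\rfloor .
$$

Let $X_h(B)$ be the sum of $\nu_h$ over the boxes within 80 of $B$. We claim that

$$
F_h(B)\le32s_0X_h(B). \tag{7}
$$

This holds at $h_0$. Assume it at level $h$, and take a box $B$ of level $h+1$. The sum of $\nu_h$ inside any box $B'$ of that level is at most $2\nu_{h+1}(B')+1$.

By Eq. (4), the intermediate flip machine then has at most $c_2(1+X_{h+1}(B))$ faults in $B^+$. The integer $c_2$ involves only $s_0$, $c$, and the number of times that neighbourhoods overlap. In particular it does not depend on $t$ or $Q$.

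Choose $t=3c_2$, which is also large enough for the statement above. If $X_{h+1}(B)=0$, Eq. (3) gives no faults. Otherwise it gives at most $16s_0(1+\frac23X_{h+1})\le32s_0X_{h+1}$. This proves Eq. (7).

Let $S$ be the sum of $\nu_K$ over all boxes in one epoch. By Eqs. (4) and (7), there is a constant $\delta'>0$ such that, for large $b$, Property 5 applies whenever $S<\delta'b$ in every epoch. Call such paths *good*. After decoding and tracing out the bath, their sum is a multiple of the identity channel.

**The weight of the other paths.** Expand a bounded function in its Newton series, and define

$$
\phi(z)=\sum_j\phi_j\prod_v\binom{z_v}{j_v},\qquad\|\phi\|=\sum_j|\phi_j|\,\eta^{\sum_vj_v}.
$$

Equation (6) gives $\|\Lambda[\phi]\|_\diamond\le\|\phi\|$. The sums may be exchanged because the Dyson series converges absolutely even with the weight $3^{\sum z_v}$. The norm is multiplicative for functions of disjoint sets of variables.

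Call an integer variable $\nu\ge0$ *$p$-small* if $\|\mathbf 1[\nu=l]\|\le p^l$ for all $l\ge1$. Since

$$
\mathbf 1[z=l]=\sum_{j\ge l}(-1)^{j-l}\binom jl\binom zj,
$$

each $z_v$ is $4\eta$-small when $\eta\le1/2$.

Let $\Sigma$ be a sum of $V'$ variables that are $p$-small and depend on disjoint sets of $z_v$, with $V'p\le1/4$. Each satisfies $\|\mathbf 1[\nu=0]\|\le1+2p$, and there are at most $V'^{\,l}$ ways to write $l$ as their sum. Hence

$$
\|\mathbf 1[\Sigma=l]\|\le(1+2p)^{V'}(V'p)^l\le2(V'p)^l. \tag{8}
$$

It follows that $\nu_{h_0}$ is $p_{h_0}$-small with $p_{h_0}=O(\eta^{1/c_1})$. Applying Eq. (8) to the two sums that give each value of $\nu_{h+1}$ yields $p_{h+1}=4V^2p_h^2$.

Fix $\eta$ so that $4V^2p_{h_0}\le1/2$. Then $p_h\le2^{-2^{h-h_0}}$. Property 8 now fixes $\kappa$, $\tau$ and $\epsilon$, and Property 6 fixes $\Delta$ and $\gamma_0$. None of these depends on $b$ or $K$.

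An epoch contains $V_*=\mathrm{poly}(b)$ boxes of $M_K$. Take $K=h_0+\lceil\log_2\log_2(4V_*)\rceil$, so that $V_*p_K\le1/4$. By Eq. (8),

$$
\|\mathbf 1[S\ge\delta'b]\|\le\beta\equiv3\cdot4^{-\delta'b}.
$$

There are $J\le1+\lambda T$ epochs, and they involve disjoint variables. If $J\beta\le1$, the paths that are not good have total norm at most $(1+\beta)^J-1\le2J\beta$.

The decoded channel is therefore within $2J\beta$ of a multiple of the identity. Trace preservation puts that multiple within $2J\beta$ of 1. So the error is at most $4J\beta$, a bound that holds trivially when $J\beta>1$.

Use $k=\lfloor\delta''b\rfloor$ of the logical qubits, with $\delta''$ small enough that $4\beta\le2^{-k}$. This gives Eq. (2). Finally,

$$
n=O\big(b\,\mathrm{polylog}\,b\cdot Q^K\big)=k\,\mathrm{polylog}\,k .\qquad∎
$$

## V. Discussion

The couplings needed for error correction by cooling can be two-body, short-range and of fixed strength. With them a line of qubits is a nearly optimal memory. The theorem also gives a one-dimensional local Lindbladian whose slow relaxation survives every sufficiently weak local perturbation. Reference [14] conjectures stability of this kind for its two-dimensional model.

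There is no conflict with the obstacles to thermal memories in low dimensions. As in Ref. [1], the cooling acts on the bare ancillas and does not satisfy detailed balance with respect to $H$. Physically, Eq. (1) describes a rotating frame in which steady drives supply power. We take that equation as the model and do not derive it from a microscopic reservoir.

Three limitations remain. First, the couplings depend on position, so the theorem does not settle the translation-invariant problem posed in Ref. [16]. Second, the encoded state must be prepared and read out by ideal operations. Third, we have not optimized any constant. The interaction range and the exponent of the logarithm are very large, and the threshold is very small, so this is an existence proof and not a design.

## Appendix A: Fault paths in continuous time

We prove Property 8, with $\lambda=1$. The main step is to show that an operation is unlikely to stay silent, whatever its neighbours do.

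We use an elementary inequality. If $A$ is Hermitian, $\|A\|\le C$, and $PAP=0$ for a projector $P$, then $|\langle A\rangle_\psi|\le2C\|(1-P)\psi\|$ for unit vectors $\psi$. Hence for every $\xi>0$,

$$
A\le\xi+C^2(1-P)/\xi. \tag{A1}
$$

Fix a cell $i$. Let $\hat N_i$ count its excited ancillas, and let $\hat N$ count those in cells $i-2,\dots,i+2$. With $T_a=\sigma_a^+L_a$, put

$$
Y=\sum_{a\in i}iB_a(T_a-T_a^\dagger).
$$

Both $Y$ and $\hat N$ commute with $H_0$. Let $\mathcal C$ be the adjoint of the cooling generator with the jumps of cell $i$ removed. Let the constant $C\ge1$ bound the norms of $Y$, $\hat N$, $\mathcal C(Y)$, $[H_1,\hat N]$ and $i[H_1,Y]+2$.

Direct evaluation gives $\mathcal C(1)=-\hat N_i$ and $\mathcal C(\hat N)\le-\hat N$. Every term of $\mathcal C(Y)$ changes $\hat N_i$, so Eq. (A1) gives, for any $\alpha>0$,

$$
\alpha\kappa\,\mathcal C(Y)\le\alpha^2\kappa^2C^2+\hat N_i .
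$$

Let $P$ project onto $\hat N=0$. In $P\,i[H_1,Y]\,P$, terms involving two different ancillas vanish. Those involving a single ancilla give $-2P[T_a^\dagger,T_a]P=-2L_a^\dagger L_aP$, and these sum to $-2P$. By Eq. (A1),

$$
i[H_1,Y]\le-1+C^2\hat N .
$$

Define $M_i=1+\alpha\kappa Y+\alpha C^2\kappa^2\hat N$. Combining these bounds,

$$
i[\Delta H_0+\kappa H_1,M_i]+\mathcal C(M_i)\le-\alpha\kappa^2\big(1-\alpha C^2-C^3\kappa\big).
$$

Take $\alpha=1/(4C^2)$ and $\kappa=1/(4C^3)$. The right side is then $-\alpha\kappa^2/2$, and $\frac12\le M_i\le2$. Including the insertions, and removing the corrections to the jumps of cell $i$, adds $O(\epsilon)$.

So for small $\epsilon$, the true adjoint generator with the physical decays of cell $i$ removed maps $M_i$ to at most $-gM_i$, where $g=\alpha\kappa^2/8$.

Now consider Eq. (6). A stall indicator with $j_v\ge2$ gives zero. One with $j_v=1$ removes the physical decays of that box from the generator, which leaves the evolution completely positive. A factor $\binom{z_v}{j_v}$ for insertions marks $j_v$ of them, and the unmarked ones resum into this evolution.

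In one window, let $I$ be the set of cells with marked stalls. For a suitable constant $\varrho$, choose $I'\subseteq I$ with $|I'|\ge|I|/\varrho$, spaced so that no local term meets two of the $M_i$. Put $M=\prod_{i\in I'}M_i$.

The contributions of the different factors add. Removing the decays of the other cells in $I$ only subtracts a positive operator. So the adjoint generator maps $M$ to at most $-g|I'|M$.

By complete positivity, the evolution contracts the norm $\|M^{1/2}(\cdot)M^{1/2}\|_1$ at rate $g|I'|$, also in the presence of a reference system. In this norm a marked insertion has size at most $4\epsilon$, because it meets at most one factor of $M$. Changing to this norm and back costs at most $4^{|I'|}$.

Integrating over the times of the marked insertions, the window contributes at most

$$
\big(4e^{-g\tau}\big)^{|I'|}\,(4\epsilon\tau)^{l},
$$

where $l$ is the number of marked insertions in it. Choose $\tau\ge1$ with $4e^{-g\tau}\le\min(1,\eta^{\varrho})$, and then $\epsilon\le\eta/(4\tau)$. Multiplying over windows gives Eq. (6). ∎

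## Appendix B: An upper bound on the lifetime

Let each qubit be replaced by the maximally mixed state at a fixed rate $\gamma>0$. Let the rest of the generator be any Lindbladian on the chain with diamond norm at most $C'n$.

In a time $\theta=1/(4C'n)$, every qubit is replaced at least once with probability

$$
p=(1-e^{-\gamma\theta})^n=e^{-O(n\log n)}.
$$

Conditioned on such a pattern of replacements, the channel is within $C'n\theta=1/4$ of a constant channel in diamond norm. The trace distance between any two states therefore contracts by a factor of at most $1-3p/4$ in each such interval. All information is lost after a time $\exp[O(n\log n)]$.
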